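\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\inc}{\mathrm{inc}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\head}[1]{\par\vspace{0.5em}\noindent\textbf{#1}}

\title{Online Network Design with Fixed Charges and Congestion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In many networks, a link incurs a fixed charge when it is first used and can carry only a limited amount of traffic. If all capacities are equal, cost and congestion can both be kept within polylogarithmic factors of optimal. For unequal capacities we know of no earlier subpolynomial guarantee, even offline.

We give a randomized online algorithm for routing in undirected graphs under arbitrary packing constraints on both the traffic and the set of edges used. On instances of size $N$, it is $2^{O(\sqrt{\log N\log\log N})}$-competitive and runs in quasi-polynomial time. We also show that the square root is the right exponent. Unless NP has randomized quasi-polynomial algorithms, no quasi-polynomial algorithm achieves ratio $2^{(\log N)^{1/2-\epsilon}}$, even offline and with a single pair of terminals. In particular, the polylogarithmic guarantees do not extend to unequal capacities.

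The same upper and lower bounds hold for bicriteria capacitated network design, and for routing with nondecreasing edge costs of polynomial growth. The latter includes energy-efficient routing with heterogeneous links.
\end{abstract}

\section{Introduction}

In this paper, we determine how well fixed charges and congestion can be controlled together in an undirected network. We work with the following problem.

\head{Online Fixed-Charge Routing (OFCR).}
Given: an undirected multigraph $G=(V,E)$, and nonnegative matrices $P$ and $Q$ with one column for each edge. Requests $(s,t)\in V\times V$ arrive over time. Goal: assign each request an $s$--$t$ path, immediately and permanently, so as to minimize
\[
\lambda=\max\{\|Px\|_\infty,\ \|Qz\|_\infty\}.
\]
Here the \emph{traffic} $x_e$ is the number of paths through $e$, and $z_e=\min\{x_e,1\}$ indicates whether $e$ is used.
\vspace{0.5em}

Rows of $P$ express edge capacities, node capacities and per-unit routing costs. Rows of $Q$ express budgets on fixed charges and bounds on degrees. We write $OPT$ for the best offline value of $\lambda$, and $N$ for a known upper bound on the numbers of vertices, edges, rows and requests. An algorithm is \emph{$\alpha$-competitive} if, for every fixed request sequence, $\lambda\le\alpha\,OPT$ with probability at least $1-1/N$.

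Bhaskar and Fleischer~\cite{BF} (see also~\cite{ABFP}) introduced online mixed packing and covering with this objective. Their motivating problems were machine scheduling, facility location and circuit routing. For the first two, where a request selects a single resource, they obtained polylogarithmic ratios with fixed charges by solving a linear program online and rounding it.

When a request needs a whole path, the usual linear program is too weak. Take $k$ requests from $s$ to $t$, and $k$ disjoint $s$--$t$ paths, each made of a free edge of capacity $1$ and an edge of cost $1$ and capacity $k$. The linear program spreads each request evenly and opens each costly edge to extent $1/k$, at total cost $1$. An integral routing with congestion $\beta$ costs at least $k/\beta$.

\head{Applications.} Two well-studied problems reduce to OFCR.

\head{Application 1: Capacitated Network Design (CND).}
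Given: an undirected graph with edge costs $c_e$ and integer capacities $u_e\ge1$. Goal: route the requests within the capacities, minimizing the total cost of the edges used. An \emph{$(\alpha,\beta)$-solution} costs at most $\alpha$ times the optimum and exceeds capacities by a factor of at most $\beta$, its \emph{congestion}.
\vspace{0.5em}

Andrews, Antonakopoulos and Zhang~\cite{AAZ} obtained polylogarithmic $\alpha$ and $\beta$ when all capacities are equal. Antoniadis et al.~\cite{AIK} improved these bounds and gave online algorithms. Krishnaswamy et al.~\cite{KNPS} handled equal node capacities offline. With unequal capacities and $\beta=1$, the problem is as hard as label cover even for one terminal pair~\cite{CKLN}. That result does not address what is possible when congestion is allowed.

\head{Application 2: Routing with Nonlinear Edge Costs (RNEC).}
Given: an undirected graph with a nondecreasing function $f_e$ on each edge, where $f_e(0)=0$ and $f_e(2x)\le2^\tau f_e(x)$ for $x\ge1$ and a constant $\tau$. Goal: route the requests so as to minimize $\sum_ef_e(x_e)$.
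\vspace{0.5em}

Concave costs give buy-at-bulk network design, which has a polylogarithmic online algorithm~\cite{CEKP}. The costs $f_e(x)=\sigma_e+\xi_ex^\tau$, for $x>0$, model the energy used by a speed-scalable link. Polylogarithmic ratios are known when $\sigma_e/\xi_e$ is the same on every edge~\cite{AAZ,AIK}. For heterogeneous links, the best ratio we know of is $O(\max_e(\sigma_e/\xi_e)^{1/\tau})$, due to Emek et al.~\cite{EKLS} offline and to Nagarajan and Wang~\cite{NW} online. This ratio can be polynomial in $N$.

\head{Our Results.} Let $\alpha_N$ denote a quantity of the form $2^{O(\sqrt{\log N\log\log N})}$.
\begin{itemize}
\item For OFCR:
\begin{itemize}
\item A randomized $\alpha_N$-competitive algorithm that runs in quasi-polynomial time. The ratio does not depend on the entries of $P$ and $Q$ (Section~\ref{sec:double}).
\item For every $\epsilon>0$, no quasi-polynomial algorithm has ratio $2^{(\log N)^{1/2-\epsilon}}$ unless NP has randomized quasi-polynomial algorithms. This holds offline, for one terminal pair (Section~\ref{sec:lower}).
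\end{itemize}
\item For CND and RNEC (Section~\ref{sec:apps}):
\begin{itemize}
\item An online $(\alpha_N,\alpha_N)$-solution for CND, given an estimate of the optimal cost, and an $\alpha_N$-competitive algorithm for RNEC.
\item For every fixed $\epsilon>0$, an offline $(N^\epsilon,N^\epsilon)$-solution for CND in polynomial time.
\item The same lower bound for both problems. For CND it applies to $\alpha$ and $\beta$ simultaneously, and for RNEC it holds with costs $\sigma_e+\xi_ex^2$.
\end{itemize}
\end{itemize}
Under this complexity assumption, the best quasi-polynomial ratio for all three problems is therefore $2^{(\log N)^{1/2\pm o(1)}}$. We leave open whether our online ratio can be attained in polynomial time, and whether unbounded computation allows a better one.

\head{Our Techniques.}
The algorithm has $O(\log_BN)$ levels, and a request of level $j$ stands for $B^j$ units of flow. Each level either routes a request itself, or carries its endpoints to \emph{hubs} and relies on the next level to connect them. The main difficulty is to choose hubs without knowing where the optimal solution concentrates its traffic. We open a hub only when $B$ earlier endpoints can be brought to it cheaply \emph{at the same time}. A double counting argument over the busy edges of the optimal solution shows that few endpoints fail to find a hub.

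We must also show that the requests passed upward remain easy to route. For this we replace the thin part of a routing by a R\"acke tree~\cite{Racke}. Every edge that is then too thin for a request of the next level is a bridge, so randomized rounding cannot overload it. We lose a factor $B$ once and a polylogarithmic factor at each level, and balancing the two gives $\alpha_N$.

Several ingredients come from earlier work. Exponential penalties are used as in~\cite{AAFPW,BF}. Sampling requests in order to buy large capacities is from~\cite{AIK}, and clustering before sampling is from~\cite{KNPS}. Our search over midpoints follows the recursive greedy method of~\cite{CP}, and Lemma~\ref{lem:order} adapts the girth argument of~\cite{AAB}.

The lower bound starts from the usual layered network for label cover. In an undirected graph, flow can evade the label cover constraints by zigzagging, but it then crosses the middle layer three times. We substitute the network into its own middle edges, so that these constant losses multiply.

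\head{Other Related Work.}
Online mixed packing and covering was extended to convex objectives in~\cite{ABC}. Dehghani et al.~\cite{DEH} used an integral version for degree-bounded Steiner forest, which constrains $z$ but not $x$. A ratio of the same form as ours appeared for offline buy-at-bulk design~\cite{CK}. Power functions without fixed charges are analyzed tightly in~\cite{LLN}. With a single request, OFCR is a robust shortest path problem, and the polylogarithmic approximation for general graphs in~\cite{LXZ} also takes quasi-polynomial time.

\section{Online Fixed-Charge Routing}

We assume that $N$ exceeds a large constant and that the endpoints of each request are connected in $G$. Logarithms are binary, and $\tO(\cdot)$ hides a fixed power of $\log N$. A vector is \emph{at most} $M$ if each of its coordinates is. Running times count arithmetic operations on reals. Standard results (T1)--(T5) are stated in the appendix.

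Fix an integer $B$ with $2^{\sqrt{\log N}}\le B\le N$, and define
\[
h:=\lfloor2\log_BN\rfloor+1,\qquad D:=h(\lceil\log N\rceil+1),\qquad C_j:=B\Lambda^j .
\]
Here $\Lambda$ is a fixed power of $\log N$, chosen in Lemma~\ref{lem:next}. As $N$ is large, $\Lambda\le\sqrt B$, and so $C_j\le N^3$ for $j\le h$. Our hidden factors depend on $\Lambda$ only through this bound.

\subsection{Pipes}

A \emph{level-$j$ pipe} between $a$ and $b$ is a sequence of \emph{steps} forming a walk from $a$ to $b$. The sequence may be empty if $a=b$. A step between two vertices is either an edge joining them or, if $j\ge1$, a \emph{bundle} of $B$ level-$(j-1)$ pipes between them.

The \emph{load} $\ell(\pi)$ of a pipe $\pi$ has one coordinate for each row of $P$ and of $Q$. A level-$j$ step along edge $e$ has load $(B^jP_e,Q_e)$, where $P_e$ and $Q_e$ are the columns of $e$. Loads add over the steps of a pipe and over the members of a bundle. Thus a pipe pays a fixed charge again each time it reuses an edge. Induction on $j$ gives the following.

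\begin{fact}\label{fact:flow}
A level-$j$ pipe $\pi$ carries a flow of value $B^j$ between its ends. If $x$ is the traffic of this flow and $z$ indicates the edges appearing in $\pi$, then $(Px,Qz)\le\ell(\pi)$ and $(Pz,Qz)\le\ell(\pi)$.
\end{fact}

For $\eta>0$, positive weights $w$ on the rows, and a load $\ell$, define
\[
(w\circ\ell)_r:=w_r\exp(\eta\ell_r),\qquad \inc_w(\ell):=\frac{\|w\circ\ell\|_1-\|w\|_1}{\eta}.
\]

\begin{lemma}\label{lem:greedy}
Let $w^0=w$ and $w^i=w^{i-1}\circ\ell_i$, and suppose that $\inc_{w^{i-1}}(\ell_i)\le\rho\,w^{i-1}\cdot\ell^*_i$ for each $i$. Let $\ell=\sum_i\ell_i$ and $\ell^*=\sum_i\ell_i^*$. If $\ell^*$ is at most $M$ and $\eta M<1/\rho$, then
\[
\inc_w(\ell)\le\frac{w\cdot\ell^*}{1/\rho-\eta M}.
\]
\end{lemma}

\begin{proof}
The increases telescope and the weights only grow. Hence
\[
\inc_w(\ell)\le\rho\,(w\circ\ell)\cdot\ell^*\le\rho\big(w\cdot\ell^*+\eta M\,\inc_w(\ell)\big).
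\]
Rearranging gives the claim.
\end{proof}

\begin{lemma}\label{lem:find}
Suppose $j<h$ and $\eta M\le1/(2D)$. Given $w$ and vertices $a,b$, we can find in time $N^{O(h\log N)}$ a level-$j$ pipe $\pi$ between them such that
\[
\inc_w(\ell(\pi))\le2\,w\cdot\ell(\pi^*)
\]
for every level-$j$ pipe $\pi^*$ between them with load at most $M$.
\end{lemma}

\begin{proof}
Erasing loops only decreases loads, so assume that $\pi^*$ and all pipes nested in it have at most $N$ steps. We define a procedure $\textsc{Find}(j,r,a,b,w)$ that competes with pipes of at most $2^r$ steps, and call it with $r=\lceil\log N\rceil$. It returns the candidate with the smallest $\inc_w$.

For $r=0$, the candidates are the empty pipe if $a=b$, the edges between $a$ and $b$, and one bundle if $j\ge1$. The bundle is built by $B$ successive calls to $\textsc{Find}(j-1,\lceil\log N\rceil,a,b,\cdot)$. For $r>0$, there is one candidate for each vertex $v$. It is built by calling $\textsc{Find}(j,r-1,a,v,\cdot)$ and then $\textsc{Find}(j,r-1,v,b,\cdot)$. Within a candidate, each call receives the weights updated by the pipes returned before it.

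We claim that a call whose recursion has depth $d\le D$ achieves the factor $1/(1-d\eta M)$. If $\pi^*$ is a single edge, this follows from $\exp(u)-1\le u/(1-u)$ for $0\le u<1$. If $\pi^*$ is a bundle, apply induction to its members and then Lemma~\ref{lem:greedy}. If $r>0$, do the same with the two halves of $\pi^*$, taking $v$ to be the vertex between them. The depth is at most $D$, so the factor is at most $2$. The number of calls is $(2N)^{O(h\log N)}B^h$.
\end{proof}

\subsection{An Algorithm for Fixed-Charge Routing Online}\label{sec:algo}

In this section we assume that $OPT\le1$, and let $x^*$ be the traffic of an optimal routing.

The algorithm runs one process for each level $j<h$. The requests of level $0$ are the input. Those of level $j+1$ are generated by level $j$, and are served as soon as they appear. We now describe level $j$. It uses the parameters
\[
\eta:=\frac1{\gamma DC_j},\qquad p:=\frac{\gamma\log N}{B},\qquad\theta:=\frac{p}{\gamma\log^2N},
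\]
where $\gamma\ge16$ is a large absolute constant.

\head{Quotes.} The level has its own weights $w$, initially all $1$. The \emph{quote} for two vertices is $\inc_w(\ell(\pi))$, where $\pi$ is the level-$j$ pipe from Lemma~\ref{lem:find}. It is infinite if the vertices are disconnected. To \emph{buy} $\pi$ is to pay the quote and replace $w$ by $w\circ\ell(\pi)$.

\head{Pools, ports and hubs.} For each \emph{scale} $y\in\{1/N,2/N,4/N,\dots\}$, the level keeps a \emph{pool} of request endpoints and a set of \emph{ports}. Endpoints of different requests are treated as distinct, even if they lie at the same vertex.

Ports are created by \emph{gathering}, which is possible only if the pool has at least $B$ members. For each vertex $a$, choose $B$ members one at a time. Each time, take the remaining member with the smallest quote to $a$, computed as if the pipes chosen so far had been bought. If these $B$ quotes sum to at most $2By$ for some $a$, buy the pipes for one such $a$. The $B$ members then leave the pool and become ports of scale $y$ with \emph{hub} $a$.

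\head{The hub graph.} The level also keeps a multigraph $J$ on $V$, initially empty. Following~\cite{BK}, a \emph{strong component} of $J$ is a maximal vertex set that induces a $B$-edge-connected subgraph, where singletons qualify. Strong components partition $V$, and can only merge as $J$ grows.

Each edge is \emph{sampled} independently with probability $p$ when it is inserted into $J$. A sampled edge is \emph{released} as soon as its ends lie in one strong component, and it then becomes a request of level $j+1$. If an insertion releases several edges and the new edge is among them, the new edge goes first. Each edge $f$ of $J$ has a length $\omega_f$, initially $1$.

\begin{algorithm}[h]
\caption{Level $j$: when request $(s,t)$ arrives}
\begin{algorithmic}[1]
\FOR{$y=1/N,\,2/N,\,4/N,\dots$}
 \IF{the quote for $s,t$ is at most $y$}
  \STATE buy the pipe and \textbf{stop}\label{line:direct}
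 \ENDIF
 \FOR{each of the two endpoints $v$}
  \IF{some port $o$ of scale $y$ has been used fewer than $16$ times, and the quote for $v,o$ is at most $y$}
   \STATE buy the pipe and use $o$; call $v$ \emph{attached} to the hub of $o$
  \ELSE
   \STATE call $v$ \emph{lonely}, add it to the pool of scale $y$, and gather as long as possible
  \ENDIF
 \ENDFOR
 \IF{in this iteration $s$ and $t$ were attached, to hubs $a$ and $b$}
  \STATE \textbf{if} $a=b$ \textbf{then stop}
  \IF{$a$ and $b$ lie in one strong component of $J$}
   \STATE \emph{jump}: take an $\omega$-shortest $a$--$b$ path of released edges, and multiply the lengths on it by $1+\theta$
   \STATE insert $ab$ into $J$ and \textbf{stop}
  \ENDIF
  \STATE insert $ab$ into $J$\label{line:insert}
 \ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

Each request of level $j$ receives a flow of value $B^j$ when it stops. If it stops in line~\ref{line:direct}, the flow uses its own pipe. Otherwise the flow follows the bought pipes from $s$ through its port to $a$, and from $b$ through the other port to $t$. Between $a$ and $b$ it follows the jump path, using a $1/B$ fraction of the flow of each level-$(j+1)$ request on that path. Finally, each input request takes an independent random path from its unit flow, with loops erased.

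The purchases of level $j$ and the growth of $J$ depend only on the requests of level $j$. In particular, they do not depend on the sampling at level $j$ or above.

We analyze each level against an offline solution of the following kind. Call an edge \emph{$j$-heavy} if $x^*_e\ge B^{j+1}$. Since $OPT\le1$,
\begin{equation}\label{eq:copies}
\text{$B$ level-$j$ steps along every $j$-heavy edge have total load at most $B\le C_j$.}
\end{equation}
A \emph{reference solution} for level $j$ assigns each request of that level a simple path between its ends. The steps of these paths are $j$-heavy edges and level-$j$ pipes, and we call the latter \emph{private}. We require that
\begin{itemize}
\item[(R1)] the private pipes, counted with multiplicity, have total load at most $C_j$;
\item[(R2)] each $j$-heavy edge $e$ is a step of at most $\Lambda^jx_e^*/B^j$ paths.
\end{itemize}
The optimal routing is a reference solution for level $0$. Indeed, treat each use of an edge with $x^*_e<B$ as a private pipe. These pipes put load at most $1$ on each row of $P$, and at most $B$ on each row of $Q$.

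In the next three lemmas, we assume that level $j$ receives a fixed sequence of $k_j\le N$ requests that has a reference solution. Lemma~\ref{lem:level} bounds what the level buys, Lemma~\ref{lem:sample} controls the jumps, and Lemma~\ref{lem:next} constructs a reference solution for the next level.

\begin{lemma}\label{lem:level}
Every request of level $j$ stops within $O(\log N)$ scales, and the pipes bought at level $j$ have total load $\tO(C_j)$.
\end{lemma}

\begin{proof}
Write $C=C_j$. Consider the execution up to the end of any iteration of the outer loop. Let $w$ be the weights at that time and $W=\|w\|_1$. The \emph{price} of a pipe $\pi$ is $w\cdot\ell(\pi)$, and a heavy edge is priced as a one-step pipe. Weights only grow, so Lemma~\ref{lem:find} with $M=4C$ gives:
\begin{quote}
$(*)$\quad If a pipe of load at most $4C$ joins two vertices, then their quote has never exceeded twice its price.
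\end{quote}
Each reference path is a pipe of load at most $2C$, by (R1) and~\eqref{eq:copies}.

Fix a scale $y$. Let $n_y$ be the number of requests that execute this scale, and $g_y$ the number of lonely endpoints at this scale.

\medskip\noindent\emph{Requests that continue.} We first show that
\begin{equation}\label{eq:continue}
n_{2y}\le2g_y .
\end{equation}
A request that continues either has a lonely endpoint or inserts an edge in line~\ref{line:insert}. The edges inserted there at scale $y$ form a multigraph on at most $g_y/B$ hubs. This multigraph has no $(B+1)$-edge-connected subgraph on two or more vertices. If it did, the ends of the last edge of that subgraph would already have been in one strong component. We can therefore split the multigraph into single vertices by repeatedly removing cuts of at most $B$ edges. So it has at most $B\cdot g_y/B$ edges, which proves~\eqref{eq:continue}.

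\medskip\noindent\emph{Lonely endpoints.} Call a lonely endpoint \emph{spent} if it became a port and was used $16$ times. At most $2n_y/16$ endpoints are spent. Call it \emph{costly} if the private pipes of its request have total price above $y/8$. By (R1), at most $16CW/y$ endpoints are costly. Call all other lonely endpoints \emph{typical}.

Let $v$ be typical. Its request did not stop in line~\ref{line:direct}, so by $(*)$ its reference path has price above $y/2$. The heavy edges on this path thus have total price above $y/8$. Walk along the path from $v$ and \emph{mark} each heavy edge, in the direction traversed, until the marked edges have total price at least $y/8$. For each marked edge, the part of the path from $v$ to the tail of that edge has price at most $y/4$. We call this part a \emph{prefix}.

Fix a directed heavy edge with tail $a$, and let $X$ be the set of typical endpoints that mark it. We claim that $|X|\le2B$.

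Suppose that the pool contains $2B$ members of $X$ when gathering is attempted. Let $\ell^*$ be the total load of their prefixes to $a$. Each private pipe occurs at most twice among these prefixes, and each heavy edge at most $2B$ times. Hence $\ell^*$ is at most $4C$, and $w\cdot\ell^*\le By/2$. At each of the $B$ choices made for $a$, more than $B$ of these members remain. By Lemma~\ref{lem:find} and averaging, the chosen quote is at most $2w'\cdot\ell^*/B$, where $w'$ denotes the weights used for that choice. Lemma~\ref{lem:greedy}, with $\rho=2$ and $\eta M\le1/4$, bounds the sum of the quotes by $4w\cdot\ell^*\le2By$. So gathering succeeds.

It follows that at most $2B$ members of $X$ enter the pool before any of them becomes a port. Once some $o\in X$ is a port, it stays available, because it is not spent. For any $v\in X$, the prefixes of $v$ and $o$ form a pipe of load at most $4C$ and price at most $y/2$. By $(*)$, an endpoint $v\in X$ handled after that time would have been attached, and so would not be lonely. This proves the claim.

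Each typical endpoint marks edges of total price at least $y/8$, and each heavy edge has two directions. By the claim and~\eqref{eq:copies},
\[
\frac y8\cdot\#\{\text{typical endpoints}\}\ \le\ 4B\sum_{e\text{ heavy}}\text{price}(e)\ \le\ 4CW .
\]
Altogether, $g_y\le n_y/8+48CW/y$.

\medskip\noindent\emph{Summing over scales.} With~\eqref{eq:continue}, we obtain
\[
2y\,n_{2y}\le\tfrac12\,y\,n_y+192\,CW .
\]
At the first scale $yn_y\le1$, so $yn_y\le384\,CW$ at every scale. Also $n_y\le N$, and $n_y=0$ for $y\ge8CW$ by $(*)$. The scales below $CW/N$ form a geometric sum, and only $O(\log N)$ other scales are executed. Hence $\sum_yy\,n_y=O(CW\log N)$.

At scale $y$, each request pays at most $2y$ outside gathering, and gathering pays at most $2y$ per lonely endpoint. The total payment $\Pi$ is therefore at most $6\sum_yy\,n_y$. Since $D\ge\log N$, we have $\eta\Pi\le W/2$ for large $\gamma$.

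The weights start with sum $W_0\le N$, and $W-W_0=\eta\Pi$. Hence $W\le2N$, and every row has load at most $\ln(2N)/\eta=\tO(C)$. Moreover, no scale above $16CN$ is executed. These bounds hold at the end of every iteration, which proves the lemma.
\end{proof}

In particular, the final graph $J$ has $O(k_j\log N)\le N^2$ edges.

\begin{lemma}\label{lem:sample}
With probability at least $1-N^{-3}$, the following hold at level $j$.
\begin{itemize}
\item[(i)] Every jump finds a path.
\item[(ii)] For every $S\subseteq V$, the number of released edges leaving $S$ is at most $2p$ times the number of edges of $J$ leaving $S$. Consequently $k_{j+1}\le k_j/\sqrt B$.
\item[(iii)] Each released edge lies on $\tO(B)$ jump paths.
\end{itemize}
\end{lemma}

\begin{proof}
The growth of $J$ is fixed. Apply (T1) to every strong component at every time. Except with probability $N^{-4}$, each such component is connected by its sampled edges, all of which have been released. This gives (i). Summing the cut bounds over the final strong components gives the first part of (ii). Taking $S$ to be single vertices gives $k_{j+1}\le2p|J|=\tO(k_j/B)\le k_j/\sqrt B$.

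For (iii), let $d_i$ be the length of the $i$th jump path when it is chosen, or $0$ if there is no path. The final total length of the edges of $J$ is $\Omega=|J|+\theta\sum_id_i$. The edge inserted by jump $i$ is sampled after $d_i$ is determined, so
\[
\mathbb E\sum_id_i=\frac1p\,\mathbb E\sum_{i\text{ sampled}}d_i .
\]
If this edge is sampled, it is the next edge to be released. Lengths only grow, so $d_i$ is at most the distance between its ends, under the final lengths, in the graph of edges released before it. By Lemma~\ref{lem:order} in the appendix, $\sum_{i\text{ sampled}}d_i=O(\Omega\log^2N)$.

For large $\gamma$ we get $\mathbb E\,\Omega\le|J|+\frac12\mathbb E\,\Omega$, and so $\mathbb E\,\Omega\le2N^2$. By Markov's inequality, $\Omega\le2N^6$ except with probability $N^{-4}$. An edge on $u$ jump paths has length $(1+\theta)^u$, and hence $u=O(\log N/\theta)=\tO(B)$.
\end{proof}

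\begin{lemma}\label{lem:next}
For a suitable $\Lambda=\tO(1)$, if Lemma~\ref{lem:sample}(ii) holds at level $j$, then level $j+1$ has a reference solution.
\end{lemma}

\begin{proof}
Form a multigraph $K$ on $V$ with unit capacities. It has one edge for each private pipe of level $j$, one for each pipe bought at level $j$, and $B$ parallel edges for each $j$-heavy edge. Each edge of $K$ represents a level-$j$ pipe. By (R1), Lemma~\ref{lem:level} and~\eqref{eq:copies}, these pipes have total load $\tO(C_j)$. There are $N^{O(1)}$ of them.

Let $T$ be the forest obtained by applying (T2) to each component of $K$. Let $T^+$ consist of $T$ together with the $j$-heavy edges, where heavy edge $e$ has capacity $\Lambda^jx^*_e/B^j\ge B$. The key property of $T^+$ is that
\begin{equation}\label{eq:bridge}
\text{every edge of $T^+$ with capacity below $B$ is a bridge.}
\end{equation}
Such an edge belongs to $T$, and fewer than $B$ edges of $K$ cross its cut. A heavy edge has $B$ copies in $K$, so it cannot cross this cut or join two components of $K$. This proves~\eqref{eq:bridge}.

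\medskip\noindent\emph{Routing the released edges.} Consider an edge $ab$ of $J$ inserted by request $(s,t)$. Route it from $a$ through a port to $s$, along the reference path to $t$, and through a port to $b$. These routes use each reference path $O(\log N)$ times and each bought pipe at most $16$ times. Replace each edge of $K$ on the routes by the corresponding path in $T$. By (R2) and the definition of the capacities in $T$, this routes $J$ in $T^+$ with congestion $O(\log N)$.

Give each released edge demand $B$. By Lemma~\ref{lem:sample}(ii), the demand across any cut of $T^+$ is at most $2pB=O(\log N)$ times the number of edges of $J$ across it. It is therefore at most $\tO(1)$ times the capacity of the cut. By (T3), these demands have a fractional routing on simple paths of $T^+$ with congestion $\tO(1)$.

Let each demand independently choose one path according to its flow, and send all $B$ units along it. A simple path uses a bridge exactly when the bridge separates its ends, so the flow on bridges does not change. By~\eqref{eq:bridge}, every other edge has capacity at least $B$. So by (T4), there is a choice of paths with congestion $\tO(1)$. Fix such a choice.

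\medskip\noindent\emph{Forming pipes.} Split the chosen paths at the vertices of $V$. Each part is either a heavy edge or a path in $T$ between two leaves, which we call a \emph{hop}. The hops, with demand $B$ each, are routed in $T$ with congestion $\tO(1)$. By (T2) they can be routed fractionally in $K$ with congestion $\tO(1)$. By (T4), we can then choose $B$ paths in $K$ for each hop so that every edge of $K$ is used $\tO(1)$ times.

A path in $K$ is a concatenation of level-$j$ pipes, and is thus a level-$j$ pipe. So each hop becomes a bundle, which we take as a private pipe of level $j+1$. These bundles have total load $\tO(C_j)$.

Each $j$-heavy edge $e$ lies on $\tO(\Lambda^jx_e^*/B^{j+1})$ chosen paths. For $(j+1)$-heavy edges this gives (R2), once $\Lambda$ exceeds the hidden factor. For the other heavy edges we have $x_e^*<B^{j+2}$, and we treat each use as a one-step private pipe of level $j+1$. These pipes put load $\tO(\Lambda^j)$ on each row of $P$, and $\tO(\Lambda^jB)=\tO(C_j)$ on each row of $Q$. The total private load is thus $\tO(C_j)$, which gives (R1) for a suitable $\Lambda$.
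\end{proof}

\begin{theorem}\label{thm:main}
If $OPT\le1$, then with probability at least $1-1/N$ the algorithm routes every request, runs in time $N^{O(h\log N)}$, and obtains $\lambda\le B\,(\log N)^{O(h)}$.
\end{theorem}

\begin{proof}
Apply Lemmas~\ref{lem:level}--\ref{lem:next} to each level in turn, conditioning on the sampling at lower levels. Except with probability $hN^{-3}$, their conclusions hold at every level. Then $k_h\le NB^{-h/2}<1$, so level $h$ receives no requests. The running time follows from Lemmas~\ref{lem:find} and~\ref{lem:level}.

Let $x^j$ be the total traffic of the flows of level $j$, and let $X_j=\|Px^j\|_\infty$. Each bought pipe is used at most $16$ times. Each flow of level $j+1$ is used $\tO(B)$ times, scaled by $1/B$. By Fact~\ref{fact:flow},
\[
X_j\le\tO(C_j)+\tO(1)\,X_{j+1},\qquad X_h=0 .
\]
Hence $X_0\le B(\log N)^{O(h)}$.

Let $z$ indicate the edges appearing in bought pipes. By Fact~\ref{fact:flow} and Lemma~\ref{lem:level}, both $Pz$ and $Qz$ are at most $\tO(C_h)$. This bounds the rows of $Q$. It also shows that any one output path adds at most $\tO(C_h)$ to a row of $P$. The paths are chosen independently, and the expected value of each row is at most $X_0$. So (T4) bounds the rows of $P$.
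\end{proof}

\subsection{A Doubling Procedure for OPT}\label{sec:double}

Take $B=\lceil2^{\sqrt{\log N\log\log N}}\rceil$. Then $h=O(\sqrt{\log N/\log\log N})$, and the bound in Theorem~\ref{thm:main} is some $\alpha=\alpha_N$.

\begin{theorem}\label{thm:ofcr}
OFCR has a randomized $2^{O(\sqrt{\log N\log\log N})}$-competitive algorithm that runs in quasi-polynomial time.
\end{theorem}

\begin{proof}
We run \emph{trials} with a guess $\varGamma$, initially the smallest positive entry of $P$ and $Q$ divided by $2\alpha$. A trial runs the algorithm with fresh randomness on the matrices $P/\varGamma$ and $Q/\varGamma$. Suppose that serving a request would fail, exceed the time bound, or raise the value of the trial's routing above $\alpha\varGamma$. We then discard that attempt, double $\varGamma$, and begin a new trial with this request.

By Theorem~\ref{thm:main}, the first trial with $\varGamma\ge OPT$ is the last one, with probability at least $1-1/N$. The objective is subadditive over trials. So if $OPT>0$, the total is at most $2\alpha\varGamma\le4\alpha\,OPT$ for the final $\varGamma$. If $OPT=0$, the first trial has value below every positive entry, and so has value $0$. The number of trials is polynomial in the input length.
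\end{proof}

\subsection{A Lower Bound for Fixed-Charge Routing}\label{sec:lower}

In this section and the next, the \emph{complexity assumption} is that NP has no bounded-error randomized quasi-polynomial algorithms.

\begin{theorem}\label{thm:lower}
Under the complexity assumption, for every $\epsilon>0$, no randomized quasi-polynomial algorithm for OFCR has ratio $2^{(\log N)^{1/2-\epsilon}}$. This holds offline, even when all requests are identical, $P$ is diagonal and $Q$ has one row.
\end{theorem}

Start with a 3SAT formula of size $\nu$. Let $g=\lceil(\log\nu)^{1/\epsilon}\rceil$, $R=2^g$ and $\delta=1/(64R^3)$. Let $(X,Y,F)$, with maps $\psi_f$, be the label cover instance given by (T5) for this $\delta$.

We build networks $G_0,\dots,G_g$, each with terminals $s$ and $t$. Let $q_i=|F|^i$. The cost of every edge equals its capacity. The network $G_0$ is one edge of capacity $1$. Apart from its terminals, $G_i$ has a vertex $s'$, the vertices in $X\cup Y$, and a vertex $(v,a)$ for each $v\in X\cup Y$ and each label $a$ of $v$. Its \emph{outer} edges are:
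\begin{itemize}
\item the edge $ss'$, of capacity $q_i$;
\item an edge $s'v$ for each $v\in X$ and an edge $vt$ for each $v\in Y$, of capacity $\deg(v)\,q_{i-1}$;
\item a \emph{label edge} from $v$ to each $(v,a)$, of capacity $\deg(v)\,q_{i-1}$.
\end{itemize}
For each $f=uv\in F$ with $u\in X$, and each label $a$ of $u$, we add a copy of $G_{i-1}$ whose terminals are $(u,a)$ and $(v,\psi_f(a))$. No copy can carry more than $q_{i-1}$ units between its terminals.

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, then $G_i$ has a subgraph of cost at most $(5i+1)q_i$ that carries an integral $s$--$t$ flow of value $q_i$.
\end{lemma}

\begin{proof}
The case $i=0$ is clear. For $i\ge1$, take the label edges of a labeling that satisfies all of $F$, and all outer edges that are not label edges. These cost $5q_i$. For each $f\in F$, apply induction in the copy selected by the labeling, and send $q_{i-1}$ units through it.
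\end{proof}

\begin{lemma}\label{lem:no}
If the formula is unsatisfiable and $i\le g$, then every subgraph of $G_i$ that carries an $s$--$t$ flow of value $\phi$ costs at least $2^i\phi$.
\end{lemma}

\begin{proof}
The case $i=0$ is clear. For $i\ge1$, divide all costs, capacities and flows by $q_{i-1}$. Let $c$ be the cost of the outer edges of the subgraph. We may assume that $\phi>0$ and $c<R\phi$. The subgraph contains $ss'$, so $|F|\le c<R\phi$.

Regard each copy as one undirected edge carrying its net flow, and decompose the flow into simple $s$--$t$ paths, discarding cycles. The outer edges form two trees, one containing $s$ and one containing $t$, and every copy joins the two. So each path uses an odd number of copies. A path with exactly one copy has the form
\[
s,\ s',\ u,\ (u,a),\ (v,\psi_f(a)),\ v,\ t .
\]
We show that such paths carry at most $\phi/2$.

Call $v\in X\cup Y$ \emph{crowded} if the subgraph contains more than $4R$ of its label edges. The one-copy paths through $v$ carry at most $\deg(v)$, and each label edge of $v$ costs $\deg(v)$. So the one-copy paths through crowded vertices carry at most $c/(4R)<\phi/4$.

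Let $M$ be the number of copies used by the other one-copy paths. Give each uncrowded vertex a uniformly random label among those whose label edges are in the subgraph, if there are any. Each of the $M$ copies is selected by this labeling with probability at least $1/(4R)^2$. For copies belonging to the same $f$, these events are disjoint. Hence $M/(4R)^2\le\delta|F|$, and so $M\le16R^3\delta\phi=\phi/4$. Each copy carries at most $1$, so these paths carry at most $\phi/4$.

At least half of the flow therefore uses three or more copies. The absolute net flows through the copies then sum to at least $2\phi$. The copies are edge-disjoint, so by induction their edges cost at least $2^{i-1}\cdot2\phi$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:lower}.}
Issue $q=q_g$ requests $(s,t)$ in $G_g$. Let $P$ be diagonal with entries $1/u_e$, and let $Q$ have entries $c_e/((5g+1)q)$, where $u_e$ and $c_e$ are the capacity and cost of $e$.

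If the formula is satisfiable, then $OPT\le1$ by Lemma~\ref{lem:yes}. Otherwise, a routing of value $\lambda$ gives a subgraph of cost at most $\lambda(5g+1)q$ that carries a flow of value $q/\lambda$. By Lemma~\ref{lem:no}, $\lambda^2\ge2^g/(5g+1)$, so $\lambda>2^{g/3}$ for large $\nu$.

The instance has size $N=\nu^{O(g^2)}$, which is quasi-polynomial in $\nu$. Moreover $\log N=O(g^{2+\epsilon})$ and $1/(2+\epsilon)>1/2-\epsilon$. Hence $(\log N)^{1/2-\epsilon}<g/3$ for large $\nu$, and an algorithm with the stated ratio would decide satisfiability. \qed

\section{CND and RNEC}\label{sec:apps}

\subsection{Algorithms for CND}

Suppose we are given an upper bound $Z>0$ on the optimal cost. Let $P$ be diagonal with entries $1/u_e$, and let $Q$ be the single row $c/Z$. Then $OPT\le1$, and Theorem~\ref{thm:main} gives the following.

\begin{corollary}\label{cor:cnd}
Given $Z$, CND has a quasi-polynomial online algorithm that obtains cost at most $\alpha_NZ$ and congestion at most $\alpha_N$, with probability at least $1-1/N$.
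\end{corollary}

Node capacities and degree bounds can be added as further rows. If $Z$ is unknown, we double it as in Section~\ref{sec:double}. This multiplies the cost by at most $4$ and the congestion by the number of trials. That number is $O(\log(N\kappa))$, where $\kappa$ is the ratio of the largest to the smallest positive cost.

Offline, the search over midpoints can be avoided.

\begin{theorem}\label{thm:offline}
For every fixed $\epsilon>0$, an $(N^\epsilon,N^\epsilon)$-solution to a feasible CND instance can be found offline in randomized polynomial time.
\end{theorem}

\begin{proof}
Take $B=\lceil N^{\epsilon/2}\rceil$, so that $h=O(1/\epsilon)$, and try all relevant powers of two for $Z$. Run the levels one after another. This is possible because no purchase depends on a higher level. We make two changes.

First, we price the cost row linearly. Its weight stays fixed at the number of rows $m$, and its term in $\inc_w(\ell)$ is $m\ell_0$, where $\ell_0$ is the cost coordinate. The proof of Lemma~\ref{lem:greedy} is unchanged. In Lemma~\ref{lem:level}, we now have $W_0\le2m$ and $\eta\Pi=W-W_0+\eta mL_0$, where $L_0$ is the total load on the cost row. So $\eta\Pi\le W/2$ gives $W\le4m$ and $L_0\le2/\eta$, and the lemma still holds.

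Second, \textsc{Find} returns a \emph{link} in place of a pipe. A level-$j$ link is a flow of value $B^j$ together with a load vector for which Fact~\ref{fact:flow} holds. Once level $i$ has finished, we allow each link bought there to be a step of a level-$i$ pipe. Bought links are then pipes when Lemma~\ref{lem:next} is applied, so its proof is unchanged.

To compute a level-$j$ link, find the best single step for every pair of vertices. This is an edge, a link from a finished level $j$, or a bundle built by $B$ successive calls at level $j-1$. Then take a shortest path with respect to the values $\inc_w$ of these steps. Combine the loads on the path by adding the cost coordinates and taking the \emph{maximum} on each capacity row.

Any cut separating the ends of the path separates the ends of one of its steps. By the max-flow min-cut theorem, the combined load therefore supports a flow of value $B^j$. Its $\inc_w$ is at most the sum over the steps, so concatenation loses nothing. The induction in Lemma~\ref{lem:find} thus applies with depth $h$. The number of calls is $(N^2B)^{O(h)}$, and Theorem~\ref{thm:main} gives the ratio $B(\log N)^{O(1/\epsilon)}$.
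\end{proof}

\subsection{An Algorithm for RNEC}

\begin{theorem}
For constant $\tau$, RNEC has a randomized $\alpha_N$-competitive algorithm that runs in quasi-polynomial time.
\end{theorem}

\begin{proof}
Suppose first that we know an upper bound $Z$ on the optimal cost. Replace each edge $e$ by parallel edges of capacity $2^i$ and cost $f_e(2^i)$, for $0\le i\le\lceil\log N\rceil$. Rounding the optimal traffic up to powers of two gives a CND solution of cost at most $2^\tau Z$.

Apply Corollary~\ref{cor:cnd}, and let $\alpha$ be its ratio. If the largest copy of $e$ in use has capacity $2^i$, then $x_e\le2\alpha2^i$, and so $f_e(x_e)\le(4\alpha)^\tau f_e(2^i)$. The routing therefore costs at most $\alpha'Z$, where $\alpha'=\alpha(8\alpha)^\tau$.

If $Z$ is unknown, double it as in Section~\ref{sec:double}, ending a trial when its own cost would exceed $\alpha'Z$. Number the trials $1,2,\dots$ from last to first, and let $x^{(i)}$ be the traffic of trial $i$. Since $\sum_i1/i^2<2$, each edge has $x_e\le2i^2x_e^{(i)}$ for some $i$. Hence
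\[
\sum_ef_e(x_e)\le\sum_i(4i^2)^\tau\sum_ef_e(x^{(i)}_e)\le\alpha'Z\sum_i(4i^2)^\tau2^{1-i}=O(\alpha'Z),
\]
where $Z$ is the final guess. With probability at least $1-1/N$, either this guess is at most twice the optimal cost, or the optimal cost and the algorithm's cost are both $0$.
\end{proof}

\subsection{A Lower Bound for CND and RNEC}

\begin{theorem}
Let $\epsilon>0$ and $\alpha=2^{(\log N)^{1/2-\epsilon}}$. Under the complexity assumption, no randomized quasi-polynomial algorithm finds an $(\alpha,\alpha)$-solution for CND, or an $\alpha$-approximation for RNEC with costs $\sigma_e+\xi_ex^2$. Both statements hold offline, for one terminal pair.
\end{theorem}

\begin{proof}
For CND, use the instance of Theorem~\ref{thm:lower}. If the formula is satisfiable, an $(\alpha,\alpha)$-solution has $\lambda\le\alpha<2^{g/3}$. Otherwise no routing has such a value.

For RNEC, use the same graph and requests, with $f_e(x)=u_e+x^2/u_e$ for $x>0$. If the formula is satisfiable, the optimal cost is at most $2(5g+1)q$.

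Suppose it is unsatisfiable, and consider a routing of cost $Mq$. An edge with $x_e>2Mu_e$ has $x_e<f_e(x_e)/(2M)$, so such edges carry total traffic at most $q/2$. Delete the paths through them, and scale the remaining paths by $1/(2M)$. This gives a flow of value at least $q/(4M)$ within the capacities, in a subgraph of cost at most $Mq$. By Lemma~\ref{lem:no}, $4M^2\ge2^g$. The gap between the two cases is at least $2^{g/2}/(4(5g+1))$, which exceeds $2^{g/3}$ for large $\nu$.
\end{proof}

\appendix
\section{Appendix}

We use the following standard results.
\begin{itemize}
\item[(T1)] \emph{Cut sampling}~\cite{Karger}. Let $d$ be a constant. Sample each edge of a $B$-edge-connected multigraph on at most $N$ vertices independently with probability $p\ge\gamma\log N/B$, where $\gamma$ is large in terms of $d$. With probability at least $1-N^{-d}$, every cut retains between $p/2$ and $2p$ times its number of edges.
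\item[(T2)] \emph{R\"acke trees}~\cite{Racke}. Every connected capacitated undirected graph $K$ on $n$ vertices has a tree $T$ with $O(n)$ nodes whose leaves are the vertices of $K$, with the following properties. The capacity of each tree edge equals the capacity of the cut that it induces in $K$. Any demands between leaves that can be routed in $T$ with congestion $1$ can be routed fractionally in $K$ with congestion $O(\log^3n)$.
\item[(T3)] \emph{Flow-cut gap}~\cite{LLR,AR}. In an undirected graph on $n$ vertices, suppose that the demand across each cut is at most its capacity. Then the demands can be routed fractionally with congestion $O(\log n)$.
\item[(T4)] \emph{Chernoff bound.} A sum of independent random variables in $[0,b]$ with mean at most $a$ is $O(a+b\log N)$ with probability at least $1-N^{-d}$, for any constant $d$.
\item[(T5)] \emph{Label cover}~\cite{ALMSS,Raz}. From a 3SAT formula of size $\nu$ and $\delta\le1/2$, one can construct in time $\nu^{O(\log(1/\delta))}$ a bipartite graph $(X,Y,F)$ without isolated vertices, label sets for its vertices, and a map $\psi_f$ for each $f=uv\in F$ with $u\in X$. A labeling satisfies $f$ if $\psi_f$ maps the label of $u$ to the label of $v$. If the formula is satisfiable, some labeling satisfies all of $F$. Otherwise, every labeling satisfies at most $\delta|F|$ edges.
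\end{itemize}

The last lemma is used in the proof of Lemma~\ref{lem:sample}.

\begin{lemma}\label{lem:order}
Consider a multigraph with at most $N$ vertices and $N^2$ edges. Its edges are ordered, and have positive lengths with sum at most $\Omega$. Let $d_f$ be the distance between the ends of $f$ in the graph of edges earlier than $f$, or $0$ if the ends are disconnected there. Then $\sum_fd_f=O(\Omega\log^2N)$.
\end{lemma}

\begin{proof}
Fix $\Delta>0$, and let $r=\Delta/(10(\log N+2))$. We show that $O(\Omega/r)$ edges have $d_f\ge\Delta$. At most $\Omega/r$ edges are longer than $r$, so it suffices to count the edges of length at most $r$ with $d_f\ge\Delta$.

Process these edges in order. When processing $f$, measure distances in the graph of all edges earlier than $f$. Assign each end of $f$ to an existing \emph{center} within distance $2r$ if there is one, and otherwise make it a new center.

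View edges as line segments, and give each center its ball of radius $r$ in the graph at the time of its creation. These balls are disjoint, because a new center is more than $2r$ from every old one in the current graph. Each ball contains length at least $r$, since $d_f\ge r$. So there are at most $\Omega/r$ centers.

Form a multigraph on the centers by joining, for each processed edge, the centers of its two ends. Suppose it has a cycle of length at most $2\log N+2$, possibly a loop, and let $f$ be the last edge of this cycle. The rest of the cycle gives a walk between the ends of $f$ that uses only earlier edges and has length at most $5r(2\log N+2)<\Delta$. This contradicts $d_f\ge\Delta$.

A multigraph on at most $N$ vertices with no such cycle has no subgraph of minimum degree $3$. It therefore has at most twice as many edges as vertices, which gives the bound $O(\Omega/r)=O(\Omega\log N/\Delta)$.

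Every $d_f$ is at most $\Omega$, and those below $\Omega/N^2$ sum to at most $\Omega$. Summing the bound over the $O(\log N)$ values $\Delta=\Omega/2^i$ in between proves the lemma.
\end{proof}

\end{document}
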